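\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\let\epsilon\varepsilon

\begin{document}

\title[Pick Interpolation in the Polydisk]
{Two Obstructions to a Pick Theorem in the Polydisk:
Transcendence and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32E30, 47A57, 03D35}

\begin{abstract}
In this paper it is proved that the Pick interpolation problem in the
polydisk $\D^d$, which for $d\le2$ is settled by the positivity of finite
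matrices, has no answer of that kind for $d\ge3$. In $\D^3$ there are
solvable Pick problems with no rational solution, and finite sets of nodes
whose Pick bodies are not semialgebraic. In $\D^{10}$ the problem is
undecidable: no algorithm determines, from algebraic nodes and values,
whether there is an interpolating analytic function bounded by one.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the possibility of a Pick theorem in the
polydisk. Given finitely many nodes $\lambda_j\in\D^d$ and values
$a_j\in\C$, the {\it Pick problem} asks for an analytic function $g$ on
$\D^d$ with $|g|\le1$ and $g(\lambda_j)=a_j$. We show that its solvability
cannot be expressed by a finite matrix condition if $d\ge3$, and cannot be
decided by any algorithm if $d\ge10$. To see what is lost, we begin with the
disk.

For $d=1$, Pick [P] proved that a solution exists if and only if the matrix
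$((1-a_j\bar a_k)/(1-\lambda_j\bar\lambda_k))$ is positive semidefinite. By
the Nehari theorem [N], this also says that a Hankel operator of finite rank
is a contraction. Three features of this result matter here. The criterion is
algebraic in the data. A solvable problem always has a rational inner
solution. And solvability can be decided by a finite computation.

For $d>1$ the analogous Pick matrix gives only a necessary condition [Am].
Cole, Lewis and Wermer [CLW] characterized solvability in every dimension by
an infinite family of matrices. Cotlar and Sadosky [CS] pointed out that such
conditions cannot be checked in practice. They obtained finite matrices, and
a link with Hankel operators, for a modified problem, in which the supremum
norm gives way to a restricted BMO norm. For the original problem, the three
features above do survive in the bidisk, through Agler's theorem
(Theorem~A below; see also [CW]).

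For $d\ge3$, Agler's condition is sufficient but not necessary, because the
von Neumann inequality fails [V]; see [AM2], and [HW] for recent work on the
resulting Schur--Agler norm. The case of three nodes was solved by Kosi\'nski
[Ko], and the problem with Taylor data has an infinite-dimensional dual
formulation [EPP]. These results do not tell whether some other finite
criterion exists, or whether every solvable problem has a rational inner
solution. To our knowledge both questions have remained open. The answer to
both is negative.

Section 1 contains the tool used throughout. It converts conditions on
Taylor coefficients into conditions at finitely many distinct nodes, without
a passage to the limit.

In Section 2 we find, inside the Schur class of $\D^3$, the analytic maps of
the disk into a lens. The Riemann map of the lens then gives solvable Pick
problems with no rational solution, and Pick bodies that are not
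semialgebraic (Theorem~\ref{main1}). The dimension three is sharp for both
statements.

In Section 3 it is shown that a large class of systems of linear inequalities
among boundary values of analytic functions can be written as Pick problems
in $\D^{10}$.

In Section 4 such a system is built from each instance of Post's
correspondence problem. It follows that the solvable Pick problems in
$\D^{10}$ with algebraic data do not form a recursive set, or even a
recursively enumerable one (Theorem~\ref{main2}). We do not know whether this
is so for $3\le d\le9$.

\subsection*{Basic Notations}

A {\it Schur function} is an analytic function on $\D^d$ bounded by $1$, and
$A(\D^d)$ is the polydisk algebra. The {\it Pick body} of a finite set of
nodes is the set of all vectors of values that Schur functions take there.
The {\it $K$-jet} of a function consists of its Taylor coefficients of order
less than $K$ at the origin. A {\it M\"obius disk} in $\D^m$ is a map
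$\psi:\D\to\D^m$ all of whose coordinates are automorphisms of $\D$. Data,
jets and rational functions are said to have {\it algebraic} entries or
coefficients when these are algebraic numbers. The letters $c$ and $C$ denote
positive constants that may change from line to line.

\section{Prescribing Taylor Coefficients by Means of Distinct Nodes}

In the disk, a Schur function that agrees at $D+1$ points with a Blaschke
product of degree at most $D$ coincides with it. In this situation finitely
many values determine all the Taylor coefficients. We apply this fact on
suitable disks in the polydisk.

Fix $m,n\ge1$ and write the points of $\D^{2+m}$ as $(z_1,z_2,w)$. The part
of an analytic function $g$ that is homogeneous of degree $2n$ in $(z_1,z_2)$
has the form
$$
(z_1z_2)^n\,p_g(z_2/z_1,w),
$$
where $p_g(u,w)$ is a Laurent polynomial of degree at most $n$ in $u$. If $g$
is a Schur function, averaging over rotations of $(z_1,z_2)$ gives
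$|p_g|\le1$ on $\T\times\D^m$.

\begin{definition}
A {\it probe} is a pair $(u,\psi)$, where $u\in\T$ and $\psi$ is a M\"obius
disk in $\D^m$. Given finitely many probes $(u_i,\psi_i)$, integers
$K,D\ge1$ and $L>n$, and Blaschke products $B_i$ of degree at most $D$, the
{\it associated Pick problem} is
\begin{equation}\label{pick}
g(z,u_iz,\psi_i(\xi))=(u_iz^2)^nB_i(\xi),
\end{equation}
for $\xi=\frac12,\frac13,\dots,\frac1{D+2}$ and all $z$ with
$(u_iz^2)^L=\xi^K$.
\end{definition}

The nodes in \eqref{pick} do not depend on the $B_i$.

\begin{lemma}\label{nec}
If a Schur function $g$ satisfies \eqref{pick}, then $p_g(u_i,\psi_i(\xi))$
has the same $K$-jet as $B_i$, for every $i$.
\end{lemma}

\begin{proof}
Replace $g$ by the average of $\omega^{-2n}g(\omega z_1,\omega z_2,w)$ over
the roots of $\omega^{2L}=1$. This preserves \eqref{pick} and $p_g$, and
leaves only the homogeneous parts of degrees $2n+2Lj$, $j\ge0$. Thus
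$$
g(z,u_iz,w)=(u_iz^2)^n\,G_i((u_iz^2)^L,w),
$$
where $G_i$ is a Schur function and $G_i(0,w)=p_g(u_i,w)$. The function
$G_i(\xi^K,\psi_i(\xi))$ agrees with $B_i$ at $D+1$ points, hence everywhere.
\end{proof}

For the converse we use a localized form of the formula by which Rudin
approximates Schur functions by rational inner functions [R, Chapter~5].

\begin{lemma}\label{suf}
Let $p(u,w)$ be a Laurent polynomial of degree at most $n$ in $u$, with
coefficients in $A(\D^m)$, such that
\begin{equation}\label{slack}
|p(u,w)|\le1-c\dist(u,E)^4\quad\hbox{on }\T\times\T^m,
\end{equation}
for a finite nonempty set $E\subset\T$. Let $(u_i,\psi_i)$ be finitely many
probes. Assume that the $u_i$ outside $E$ are distinct, and that
$p(u_i,\psi_i)$ is a finite Blaschke product whenever $u_i\in E$.

Then, for every $K$, there are $L$, $D$ and $B_i$ such that \eqref{pick} is
solvable and $B_i$ has the same $K$-jet as $p(u_i,\psi_i)$. For $u_i\in E$ we
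have $B_i=p(u_i,\psi_i)$. For $u_i\notin E$, $B_i$ has algebraic coefficients
if that jet is algebraic.
\end{lemma}

\begin{proof}
Let $E'$ be the union of $E$ with all the $u_i$. Around the $u_i\notin E$
choose disjoint closed arcs $I_i$ that miss $E$. On them, $|p|\le1-c$. We
introduce a new variable $\eta\in\T$, and construct a correction
$\Delta_i(u,\eta,w)$ for each $u_i\notin E$.

Fix such an $i$. After a M\"obius change in each $w_j$, used only to define
$\Delta_i$, we may assume that $\psi_i(\xi)=(\xi,\dots,\xi)$. Take a
trigonometric polynomial $\phi(u)$ with
$$
0\le\phi\le1-c|u-u_i|^2,\qquad \phi(u_i)=1,\qquad
\phi=0\hbox{ on }E'\setminus\{u_i\}.
$$
To get one, start from a real trigonometric polynomial with these values and
with zero derivative at $u_i$, square it, and multiply by a high power of
$|u+u_i|^2/4$.

Let $\epsilon>0$. Splitting off Taylor polynomials in one variable at a time,
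and approximating the remainders by polynomials, we can write
$$
p=Q_0+\sum_{j=1}^m w_j^{2K}R_j,\qquad |R_j|\le\epsilon.
$$
Here $Q_0$ is a polynomial in $w$, $u$ and $u^{-1}$, and the $R_j$ are Laurent
polynomials in $u$ with coefficients in $A(\D^m)$. Put
$Q=Q_0+\eta\pi(w_1)$, where $\pi$ is a polynomial with $|\pi|\le\epsilon$ on
$\T$, chosen so that the coefficients of order at least $K$ of
$Q(u_i,\xi^K,\xi,\dots,\xi)$ are algebraic. Those of lower order form the
$K$-jet of $p(u_i,\psi_i)$.

Let $l$ bound the degree of $Q$ in $\eta$ and in each $w_j$. For a large
integer $M$, define on the torus
$$
Y=\phi^M\eta\,(\eta w_1\cdots w_m)^l\,
\frac{\eta+w_1^K+\dots+w_m^K}{m+1},
$$
$$
\Delta_i=\frac{(1-|Q|^2)Y}{1+\bar QY}
+\phi^M\eta\Bigl(\pi(w_1)-\sum_j(2w_j^K-\eta)R_j\Bigr).
$$
Then
\begin{equation}\label{ident}
p+\Delta_i=\frac{Q+Y}{1+\bar QY}+(1-\phi^M)(p-Q)
+\phi^M\sum_j(w_j^K-\eta)^2R_j.
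\end{equation}

Let $u\in I_i$. For small $\epsilon$ we have $|Q|\le1-c$, so the first term
on the right of \eqref{ident} has modulus at most $1-c(1-|Y|)$. Moreover
$$
1-|Y|\ge c\Bigl(1-\phi^M+\sum_j|w_j^K-\eta|^2\Bigr),
$$
so the other two terms are bounded by $C\epsilon(1-|Y|)$. These constants do
not depend on $\epsilon$ or $M$. Fixing $\epsilon$ small, we obtain
\begin{equation}\label{near}
|p+\Delta_i|\le1-c|u-u_i|^2\quad\hbox{for }u\in I_i,
\end{equation}
uniformly in $M$. Outside $I_i$ we have $\phi\le1-c$ and
$\phi\le C\dist(u,E'\setminus\{u_i\})^2$. Hence, as $M\to\infty$,
\begin{equation}\label{far}
|\Delta_i|\le C\phi^M=o(1)\dist(u,E'\setminus\{u_i\})^4
\quad\hbox{for }u\notin I_i.
\end{equation}
By \eqref{slack}, \eqref{near} and \eqref{far}, the function
$\tilde p=p+\sum_i\Delta_i$ has modulus at most $1$ once $M$ is large.

For such $M$ we also have $\sup|\bar QY|<1$. Both $Y/\eta$ and $\bar QY/\eta$
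are polynomials in $\eta$, $w$, $u$ and $u^{-1}$. Expanding
$(1+\bar QY)^{-1}$, we see that $\Delta_i$ is a uniformly convergent sum
$\sum_{j\ge1}\eta^jh_j$, where $h_j$ is a Laurent polynomial in $u$ of degree
at most $Cj$, with coefficients in the polydisk algebra in $(\eta,w)$.
Therefore, for large $L$,
$$
g=(z_1z_2)^n\,\tilde p(z_2/z_1,(z_1z_2)^L,w)
$$
belongs to the unit ball of $A(\D^{2+m})$.

It remains to check that $B_i(\xi)=\tilde p(u_i,\xi^K,\psi_i(\xi))$ is as
stated. It has the right $K$-jet, since the corrections are divisible by
$\eta$. At $u_i\in E$ they all vanish. At $u_i\notin E$ only $\Delta_i$
contributes, $Y$ reduces to a power of $\xi$, and \eqref{ident} gives
$B_i=(Q+Y)/(1+\bar QY)$. This is a finite Blaschke product, whose
coefficients are algebraic if those of $Q(u_i,\xi^K,\xi,\dots,\xi)$ are.
\end{proof}

\section{Pick Problems in the Tridisk With No Rational Solution and No Matrix
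Criterion}

In two variables the situation is described by the following result.

\begin{thmA}[{\normalfont[Ag], [AM1]}]
The Pick problem with nodes $(\lambda_j,\mu_j)\in\D^2$ and values $a_j$ is
solvable if and only if there are positive semidefinite matrices $\Gamma$ and
$\Gamma'$ with
$$
1-a_j\bar a_k=(1-\lambda_j\bar\lambda_k)\Gamma_{jk}
+(1-\mu_j\bar\mu_k)\Gamma'_{jk}.
$$
In that case it has a rational inner solution.
\end{thmA}

By the Tarski--Seidenberg theorem [BCR], projections of semialgebraic sets
are semialgebraic and can be computed. So the Pick bodies of $\D^2$ are
semialgebraic, and solvability in $\D^2$ is decidable for algebraic data.

We now pass to $\D^3$, using the notation of Section 1 with $m=1$ and $n=2$.
Put $s=(u+u^{-1})/2$. For $0<a<1$ consider the lens
$$
\Omega=\{F\in\C:\ |1+ia-F|<1,\ |1-ia-F|<1\}.
$$
If $a=\cos(\pi\gamma/2)$, with $0<\gamma<1$, its vertices are
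$1\pm\sqrt{1-a^2}$ and its interior angles equal $\pi\gamma$. Hence
$$
F_\gamma(w)=1+\sqrt{1-a^2}\;
\frac{(1+w)^\gamma-(1-w)^\gamma}{(1+w)^\gamma+(1-w)^\gamma}
$$
maps $\D$ conformally onto $\Omega$, with $F_\gamma(0)=1$ and
$$
F_\gamma'(0)=\beta(a):=\frac2\pi\sqrt{1-a^2}\,\arccos a.
$$

\begin{proposition}\label{lens}
\begin{enumerate}
\item[(i)] The function $p=1+ias-F_\gamma(w)s^2$ satisfies \eqref{slack}
with $E=\{\pm1,\pm i\}$.
\item[(ii)] Let $b>0$, and let $g$ be a Schur function on $\D^3$ with
\begin{equation}\label{jet}
p_g=1+ias-(1+bw)s^2+O(w^2).
\end{equation}
Then $b\le\beta(a)$. If $b=\beta(a)$, then $p_g=p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $F\in\overline\Omega$ and $-1\le s\le1$ we have
$1-|1+ias-Fs^2|^2=s^2T(s)$, where
$$
T(s)=2\Re F-s^2(\Re F)^2-(a-s\Im F)^2.
$$
This quadratic has leading coefficient $-|F|^2$, and $T(\pm1)\ge0$. Thus
$T(s)\ge|F|^2(1-s^2)$. Since $0\notin\overline\Omega$, we get
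$1-|p|^2\ge cs^2(1-s^2)$, which implies \eqref{slack}.

(ii) We have $p_g(\pm i,0)=1$, so $p_g(\pm i,w)=1$ for all $w$, by the maximum
principle. As $|p_g|\le1$, the derivative of $p_g(e^{i\vartheta},w)$ in
$\vartheta$ at these two points is purely imaginary. Being analytic in $w$,
it is constant. So $p_g(u,w)-p_g(u,0)$ has double zeros at $u=\pm i$. A
Laurent polynomial of degree $2$ with these zeros is a multiple of $s^2$.
Therefore
$$
p_g=1+ias-F(w)s^2,\qquad F(0)=1,\quad F'(0)=b,
$$
with $F$ analytic. Taking $s=\pm1$ and using the maximum principle again, we
find that $F(\D)\subset\Omega$. The Schwarz lemma for $F_\gamma^{-1}\circ F$
gives both assertions.
\end{proof}

\begin{remark}
Applying (i) with $F_\gamma(w)$ replaced by $F_\gamma(\rho w)$, $0<\rho\le1$,
we obtain an explicit example for Taylor data. For $b>0$, the polynomial
$$
z_1^2z_2^2+\tfrac{ia}2z_1z_2(z_1^2+z_2^2)-\tfrac14(1+bw)(z_1^2+z_2^2)^2
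$$
is the Taylor polynomial of degree five of a Schur function if and only if
$b\le\frac2\pi\sqrt{1-a^2}\arccos a$.
\end{remark}

\begin{theorem}\label{main1}
Let $d\ge3$.
\begin{enumerate}
\item[(a)] There is a solvable Pick problem in $\D^d$, with algebraic data,
that has no rational solution.
\item[(b)] There is a finite set of nodes in $\D^d$ whose Pick body is not
semialgebraic.
\end{enumerate}
\end{theorem}

\begin{proof}
By placing the nodes in $\D^3\times\{0\}$, we may assume $d=3$. Fix five
distinct algebraic points $u_j\in\T\setminus E$, and use the probes
$(u_j,\mathrm{id})$ with $K=2$. Call $(B_1,\dots,B_5)$ {\it adapted to}
$(a,b)$ if the $2$-jet of $B_j$ is that of the right side of \eqref{jet} at
$u=u_j$. Five values determine a Laurent polynomial of degree $2$. So, by
Lemma~\ref{nec}, every solution of \eqref{pick} with adapted $B_j$ satisfies
\eqref{jet}. By Lemma~\ref{suf} and Proposition~\ref{lens}(i), for each $a$
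there is a solvable problem \eqref{pick} adapted to $(a,\beta(a))$.

(a) Take $\gamma=1/2$. Then $a=1/\sqrt2$ and $\beta(a)=1/(2\sqrt2)$, so this
problem can be chosen with algebraic data. By Proposition~\ref{lens}(ii),
every solution satisfies
$$
\frac1{4!}\frac{\partial^4g}{\partial z_1^4}(0,0,w)=-\frac14F_{1/2}(w).
$$
The left side is rational if $g$ is, and $F_{1/2}$ is not rational.

(b) The nodes depend only on $L$ and $D$. Let $S_{L,D}$ be the set of
$(a,b)\in(0,1)\times(0,\infty)$ for which \eqref{pick} is solvable with some
adapted Blaschke products of degree at most $D$. If all Pick bodies were
semialgebraic, so would be each $S_{L,D}$, by the Tarski--Seidenberg theorem.

Every $S_{L,D}$ lies in $\{b\le\beta(a)\}$, and every point of the graph of
$\beta$ belongs to some $S_{L,D}$. So one of these sets has uncountably many
boundary points on the graph. The boundary of a semialgebraic subset of the
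plane lies in the zero set of a nonzero polynomial. Since $\beta$ is real
analytic, that polynomial vanishes on the whole graph. Then $\arccos$ would
be an algebraic function, which it is not.
\end{proof}

\begin{remark}
Part (b) excludes every criterion of the type of Pick's or Agler's: the
positivity of finitely many finite matrices whose entries are polynomials in
the values, their conjugates and finitely many auxiliary unknowns. The sizes
of the matrices and the coefficients of the polynomials may depend on the
nodes in any way whatever.
\end{remark}

\section{Systems of Linear Inequalities on the Torus as Pick Problems in
$\D^{10}$}

The example of Section 2 rests on two facts. At a point where a function
bounded by $1$ equals $1$, its derivatives satisfy linear inequalities. And a
bound on the degree ties together the derivatives at different points. With
more variables, these facts can produce any finite system of inequalities.

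In this section $(t,x,y)\in\T^3$, and
$$
\mathcal H=\{W(x,y):\ xyW\in H^\infty(\D^2)\},\qquad
\mathcal E=t^{-1}\mathcal H+\mathcal H+t\mathcal H+t^2\mathcal H.
$$
A {\it carrier} $\mathcal C$ is either $\T^2$ or the graph
$\{(\xi,\gamma(\xi)):\xi\in\T\}$ of an automorphism
$\gamma(\xi)=e(\xi-a)/(1-\bar a\xi)$ with algebraic coefficients. On a graph,
$W\in\mathcal H$ is defined almost everywhere through the boundary values of
$(xyW)(\xi,\gamma(\xi))$. The {\it jet of $W$ on} $\mathcal C$ is the $9$-jet
of $xyW$ if $\mathcal C=\T^2$, and that of $(xyW)(\xi,\gamma(\xi))$ if
$\mathcal C$ is a graph. Relations on a carrier are understood to hold almost
everywhere.

\begin{lemma}\label{zero}
If $W\in\mathcal H$ has zero jet on $\mathcal C$ and $\Re W\ge0$ on
$\mathcal C$, then $\Re W=0$ on $\mathcal C$.
\end{lemma}

\begin{proof}
On $\T^2$ the mean of $W$ is the coefficient of $xy$ in $xyW$, which is zero.
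On a graph,
$$
|1-\bar a\xi|^2W=\bar e\,(1-\bar a\xi)^2\xi^{-2}(xyW)(\xi,\gamma(\xi))
$$
is analytic and vanishes at $0$, so it has mean zero.
\end{proof}

\begin{definition}
A {\it system} in unknowns $V_1,\dots,V_{N-2}\in\mathcal E$ consists of
inequalities
\begin{equation}\label{sys}
\Re\sum_j\alpha_{ij}V_j(t_i,\cdot)\ge0\quad\hbox{on }\mathcal C_i,
\qquad i=1,\dots,q,
\end{equation}
with rational $\alpha_{ij}$, algebraic $t_i\in\T$ and carriers $\mathcal C_i$.
In addition, some unknowns are {\it marked}, and the jets on $\T^2$ of their
four coefficients are prescribed and algebraic. Put
$$
\rho_i=|t-t_i|^2\qquad\hbox{or}\qquad
\rho_i=|t-t_i|^2+|y(1-\bar ax)-e(x-a)|^2,
$$
according as $\mathcal C_i$ is $\T^2$ or a graph. A solution is
{\it regular} if the $V_j$ are continuous on $\T^3$ and
$\Re\sum_j\alpha_{ij}V_j\ge-C\sqrt{\rho_i}$ on $\T^3$, for every $i$.
\end{definition}

Note that $\rho_i\in\mathcal E$, and that $\sqrt{\rho_i}$ is comparable to the
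distance to $\{t_i\}\times\mathcal C_i$.

\begin{theorem}\label{real}
From each system one can compute a sequence of Pick problems in $\D^{10}$,
with algebraic data, having the following properties.
\begin{enumerate}
\item[(a)] If one of them is solvable, the system has a solution.
\item[(b)] If the system has a regular solution, one of them is solvable.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. The unknowns will sit on the
vertical lines of a grid, and the inequalities will be read off at the ends
of its horizontal lines.

Adding an idle unknown if necessary, assume that $N\ge3$ is odd. Put
$$
\alpha_{i,N-1}=-\sum_{j\le N-2}\alpha_{ij},\qquad \alpha_{iN}=0,\qquad
\alpha_{0j}=\alpha_{q+1,j}=0,\qquad \rho_0=0.
$$
Choose rational points $s_1<\dots<s_N$ and $r_0<\dots<r_{q+1}$ in $(-1,1)$,
with Lagrange bases $e_j(s)$ and $\ell_i(r)$. The numbers
$\kappa_j=(1-s_j)e_j(1)$ are nonzero, and $\sum\kappa_j=0$, as is seen by
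interpolating $1-s$. Let $\theta(s)$ be a monic polynomial of degree $(N+1)/2$
with simple rational roots in $(-1,1)$, different from the $s_j$.

Let $\epsilon,A,\delta$ be positive rational parameters, with
$\epsilon|\alpha_{ij}|<|\kappa_j|$ for all $i,j$. Define polynomials $b_j(r)$
of degree $q+1$ by
$$
b_j(r_i)=(-1)^i\bigl((1-s_j)(1+\epsilon\alpha_{ij}/\kappa_j)\bigr)^{1/2},
\qquad 0\le i\le q+1.
$$
Each has $q+1$ simple roots in $(-1,1)$. For any $U_1,\dots,U_N$, the
polynomials $\pi_i(s)=\sum_jU_jb_j(r_i)^2e_j(s)$ satisfy
\begin{equation}\label{end}
\pi_i(1)=\sum_j\kappa_jU_j+\epsilon\sum_j\alpha_{ij}U_j.
\end{equation}

Let $\mathcal Q$ be the space of polynomials $P(\tau,s,r)$ of degrees at most
$2$, $2N$ and $2q+2$ in these three variables, with coefficients in
$\mathcal E$. Call $P$ {\it contractive} if $|P|\le1$ for $0\le\tau\le1$ and
$s,r\in[-1,1]$. Call $P$ {\it admissible} if the following hold, where
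(i) and (ii) are required for each $i=1,\dots,q$, at $t=t_i$.
\begin{enumerate}
\item[(i)] For $\tau=0$ and $(s,r)$ on any of the lines $s=s_j$, $r=r_0$,
$r=r_i$, the jet of $P$ on $\mathcal C_i$ is that of the constant $1$.
\item[(ii)] For all $\tau$, the jet of $P$ on $\mathcal C_i$ is that of
$1-\delta A\tau^2$ at the following points $(s,r)$: those with $s=s_j$ and
$b_j(r)=0$; those with $\theta(s)=0$ and $r\in\{r_0,r_i\}$; and $(1,r_0)$.
\item[(iii)] If $V_j$ is marked, or $j=N-1$, then at $(s_j,r_0)$ and for all
$\tau$ and $t$, the jet of $P$ on $\T^2$ is that of
$$
1-\delta\bigl(\tau\,\theta(s_j)^2(1-s_j)U_j+A\tau^2\bigr).
$$
Here $U_{N-1}=1$, and $U_j=1+\epsilon V_j$ with the prescribed jets if $V_j$
is marked.
\end{enumerate}

\begin{lemma}\label{gridnec}
If $\mathcal Q$ contains a contractive admissible $P$, the system has a
solution.
\end{lemma}

\begin{proof}
Put $G=-\delta^{-1}\partial_\tau P|_{\tau=0}$ and
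$$
U_j=\frac{G(s_j,r_0)}{\theta(s_j)^2(1-s_j)}\in\mathcal E.
$$
Fix $i$, and work at $t=t_i$ on $\mathcal C_i$. By Lemma~\ref{zero} applied to
$1-P$, we have $\Re P=1$ at $\tau=0$ on the lines of (i), within the square
$[-1,1]^2$. Hence $\Re G\ge0$ there. By (ii) and Lemma~\ref{zero}, $\Re G=0$
at the points listed in (ii).

Interior zeros of a nonnegative polynomial are at least double. Counting
degrees on the line $s=s_j$, we get
$$
\Re G(s_j,r)=\theta(s_j)^2b_j(r)^2\Re U_j.
$$
On the lines $r=r_l$, for $l=0$ and $l=i$, $\Re G$ is $\theta^2$ times a
polynomial of degree at most $N-1$. That polynomial agrees with $\Re\pi_l$ at
the $N$ points $s_j$, so it equals $\Re\pi_l$. Thus $\Re\pi_0(1)=0$ and
$\Re\pi_i(1)\ge0$, and \eqref{end} gives $\Re\sum_j\alpha_{ij}U_j\ge0$.
Therefore the functions $V_j=(U_j-U_{N-1})/\epsilon$ satisfy \eqref{sys}. By
(iii) they have the prescribed jets.
\end{proof}

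\begin{lemma}\label{gridsuf}
If the system has a regular solution, then for suitable $\epsilon,A,\delta$
there is an admissible $P\in\mathcal Q$ with continuous coefficients and
$|P|^2\le1-\delta\tau^2$ for $0\le\tau\le1$ and $s,r\in[-1,1]$.
\end{lemma}

\begin{proof}
Put $U_j=1+\epsilon V_j$ for $j\le N-2$ and $U_{N-1}=1$, and define $U_N$ by
$\sum\kappa_jU_j=0$. Then $U_j=1+O(\epsilon)$ for all $j$, and the
coefficients of $\pi_i$ differ from those of $1-s$ by $O(\epsilon)$. Fix
$\epsilon$ so small that, at every point of $\T^3$, we have $\Re U_j\ge1/2$
and each $\Re\pi_i$ is decreasing on $[-1,1]$. By \eqref{end},
$$
\pi_0(1)=0,\qquad \pi_i(1)=\epsilon^2\sum_{j\le N-2}\alpha_{ij}V_j.
$$
So regularity gives $\Re\pi_i\ge-C\sqrt{\rho_i}$ on $[-1,1]$, for
$0\le i\le q$. Define
$$
G=\theta(s)^2\sum_jU_jb_j(r)^2e_j(s),\qquad h=h_1h_2,
$$
$$
h_1=\prod_j(s-s_j)^2,\qquad
h_2=\ell_{q+1}(r)^2+\sum_{i=1}^q\rho_i\,\ell_i(r)^2.
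$$

We claim that $\Re G\ge-C\sqrt h$. Since $G$ is Lipschitz in $s$ and
$\Re G\ge0$ on the lines $s=s_j$, we have $\Re G\ge-C\sqrt{h_1}$. If $r_i$ is
the point of $\{r_0,\dots,r_q\}$ nearest to $r$, then
$|r-r_i|+\sqrt{\rho_i}\le C\sqrt{h_2}$. Since $G(s,r_i)=\theta^2\pi_i$, this
gives $\Re G\ge-C\sqrt{h_2}$. Finally, if both $h_1$ and $h_2$ are small, then
$(s,r)$ is near a point $(s_j,r_i)$, and there $\Re G\ge c$. These three facts
prove the claim.

Let $X=\tau G+A(\tau^2+h)$. For $A$ large the claim gives
$\Re X\ge\tau^2+h$. Also $|X|^2\le C(\tau^2+h)$. Hence $P=1-\delta X$
satisfies $|P|^2\le1-\delta\tau^2$ for small $\delta$, and it belongs to
$\mathcal Q$. On the sets in (i)--(iii) we have $h=0$, at the points in (ii)
we have $G=0$, and $G(s_j,r_0)=\theta(s_j)^2(1-s_j)U_j$. So $P$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
Use Section 1 with $n=2$, $m=8$ and $w=(\zeta,x,y)$, where
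$\zeta=(\zeta_1,\zeta_1',\zeta_2,\zeta_2',\zeta_3,\zeta_3')$. Put
$$
\tau=\frac{2-u-u^{-1}}4,\quad
s=\frac12\Bigl(\frac{\zeta_1'}{\zeta_1}+\frac{\zeta_1}{\zeta_1'}\Bigr),\quad
r=\frac12\Bigl(\frac{\zeta_2'}{\zeta_2}+\frac{\zeta_2}{\zeta_2'}\Bigr),\quad
t=\frac{\zeta_3'}{\zeta_3},
$$
$$
\mu(\zeta)=(\zeta_1\zeta_1')^{2N}(\zeta_2\zeta_2')^{2q+2}\zeta_3^2\zeta_3'.
$$
Let $\nu$ be the degree of $\mu$, and let $K=\nu+9$.

For $P\in\mathcal Q$, the function $p=\mu\,xy\,P$ is analytic in $w$ and is a
Laurent polynomial of degree at most $2$ in $u$. Conversely, let $g$ be a
Schur function on $\D^{10}$. Take the part of $p_g$ that has the same degree
of homogeneity as $\mu$ in each pair $(\zeta_j,\zeta_j')$. Average it under
$u\mapsto u^{-1}$ and the exchanges $\zeta_1\leftrightarrow\zeta_1'$ and
$\zeta_2\leftrightarrow\zeta_2'$. The result is $\mu\,xy\,P_g$ for a
contractive $P_g\in\mathcal Q$.

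Admissibility amounts to finitely many {\it tests}. Each prescribes the
$9$-jet of $(xyP)(\tau,s,r,t,\psi(\xi))$, at one algebraic point
$(s,r,t)\in[-1,1]^2\times\T$ and on one M\"obius disk $\psi$ in $\D^2$, either
for $\tau=0$ (in (i)) or for all $\tau$ (in (ii) and (iii)). Indeed, $P$ is a
polynomial along each line, and a jet on $\T^2$ is determined by the jets on
nine disks $(\xi,e\xi)$.

For each test choose an algebraic $\omega\in\T^6$ lying over $(s,r,t)$. Take
its orbit under the two exchanges and under multiplication of each pair by
$K$-th roots of unity. For $\omega$ in this orbit, let
$\Psi_\omega(\xi)=(\xi\omega,\psi(\xi))$. Averaging over the orbit and over
$u,u^{-1}$ gives
\begin{equation}\label{orbit}
\operatorname{Av}\ \overline{\mu(\omega)}\,p_g(u,\Psi_\omega(\xi))
=\xi^\nu(xyP_g)(\tau,s,r,t,\psi(\xi))+O(\xi^K),
\end{equation}
because the other homogeneous parts that survive have degree at least
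$\nu+K$ in $\zeta$.

For a test from (i), use the probes $(1,\Psi_\omega)$. For any other test, use
five probes $(u,\Psi_\omega)$ for each $\omega$, with algebraic $u\ne1$, never
repeating a value of $u$. The {\it target} of a probe is the $K$-jet obtained
by multiplying the jet prescribed in its test by $\mu(\omega)\xi^\nu$. Now
list all the problems \eqref{pick} for these probes, over all choices of
$\epsilon,A,\delta,L,D$ and of Blaschke products with algebraic coefficients
whose $K$-jets are the targets. Discard those that assign two values to one
node. This list is computable.

(a) Let $g$ solve one of the problems. By Lemma~\ref{nec}, $p_g$ has the
target jet at every probe. Where five values of $u$ were used, it then has the
corresponding jet for all $u$. By \eqref{orbit}, $P_g$ is admissible, and
Lemma~\ref{gridnec} applies.

(b) Let $P$ be given by Lemma~\ref{gridsuf}, and let $p=\mu\,xy\,P$. Since
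$\tau=|1-u|^2/4$ on $\T$, \eqref{slack} holds with $E=\{1\}$. At every probe
$p$ has the target jet. For the probes with $u=1$ we have $P=1$, so
$p(1,\Psi_\omega)$ is $\mu(\omega)\xi^\nu$ times the product of the two
coordinates of $\psi$. This is a Blaschke product with algebraic coefficients.
Lemma~\ref{suf} now provides a solvable problem in the list.
\end{proof}

\section{Post's Correspondence Problem and the Undecidability of Pick
Interpolation}

A {\it Post instance} is a list of pairs $(\mathbf a_i,\mathbf b_i)$,
$1\le i\le k$, of words in the letters $1$ and $2$. A {\it match} is a
nonempty sequence of indices with
$\mathbf a_{i_1}\cdots\mathbf a_{i_l}=\mathbf b_{i_1}\cdots\mathbf b_{i_l}$.

\begin{thmB}[{\normalfont[Po]}]
No algorithm decides whether a Post instance has a match.
\end{thmB}

The instances with a match can be enumerated, so those without one are not
recursively enumerable.

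We use the standard translation into matrices (compare [Pa] and [BC]). Read
two words as numbers $X$ and $Y$ in base $3$; they are equal exactly when
$X=Y$. Appending $\mathbf a_i$ and $\mathbf b_i$ acts linearly on
$(X^2,XY,Y^2,X,Y,1)$. Adding a seventh coordinate that is always sent to $0$,
we get $7\times7$ matrices $M_i$ with nonnegative integer entries. Let
$$
\mathbf e=(0,0,0,0,0,1,1),\qquad \Lambda(v)=v_1-2v_2+v_3-v_6+v_7.
$$
Then $\Lambda(\mathbf e)=0$, and on a nonempty product applied to $\mathbf e$
the form $\Lambda$ takes the value $(X-Y)^2-1$. So there is no match if and
only if
\begin{equation}\label{post}
\Lambda(M_{i_1}\cdots M_{i_l}\mathbf e)\ge0
\quad\hbox{for all $l\ge0$ and all }i_1,\dots,i_l.
\end{equation}

To express \eqref{post} by a system we need two devices. The first forces a
real part to vanish on an arc. Let $J\subset\T$ be a proper closed arc with
algebraic endpoints. Let $\varphi$ be a M\"obius map of $\D$ onto the upper
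half-plane, with algebraic coefficients, that takes $J$ onto $[0,\infty]$, and
let $x_0$ be its pole. Put
$$
S_J(x)=-\frac{(x-x_0)^2}{x_0x}\sqrt{\varphi(x)},
$$
which equals $|x-x_0|^2\sqrt{\varphi(x)}$ on $\T$. Then $xS_J\in A(\D)$ has
algebraic Taylor coefficients. On $\T$, the function $S_J$ is positive in the
interior of $J$, and is a nonnegative multiple of $i$ elsewhere.

For $S=S_J(x)$ or $S=S_J(y)$, define the {\it seed}
$$
\Sigma_S=\frac{t^2-it^{-1}}{1-i}\,S\in\mathcal E.
$$
Its {\it seed conditions}, for a marked unknown $\Sigma$, are that $\Sigma$
have the jets of $\Sigma_S$ and that, on $\T^2$,
$$
\Re\Sigma(t,\cdot)=0\ \hbox{ for }t^3=i,\qquad
\Re\Sigma(1,\cdot)\ge0,\qquad \Re\Sigma(-1,\cdot)\le0.
$$

\begin{lemma}\label{seed}
The function $\Sigma_S$ satisfies its seed conditions. Every
$\Sigma\in\mathcal E$ that satisfies them has $\Re\Sigma(1,\cdot)=\Re S$.
\end{lemma}

\begin{proof}
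The first statement holds because $\Sigma_S$ equals $0$, $S$ and $iS$ at the
points in question. For the second, let $S'\in\mathcal H$ be $1-i$ times the
coefficient of $t^2$ in $\Sigma$. Then
$$
\Re\Bigl(\Sigma-\frac{t^2-it^{-1}}{1-i}\,S'\Bigr)
$$
is a real trigonometric polynomial in $t$ of degree at most $1$ with three
zeros, so it vanishes. Taking $t=\pm1$, we get
$\Re\Sigma(1,\cdot)=\Re S'\ge0$ and $\Im S'\ge0$. In particular
$\Im S'^2\ge0$.

The functions $(xyS')^2$ and $(xyS)^2$ have the same $9$-jet. Hence $S'^2$ has
the same mean as the real function $S^2$, and so $S'^2$ is real. The spectra
of these two real functions lie in $[-2,\infty)^2$, and therefore in
$[-2,2]^2$. Equality of the jets now gives $S'^2=S^2$. Since $S'$ and $S$ take
values in the closed first quadrant, $S'=S$.
\end{proof}

The second device makes an unknown depend essentially on one variable.

\begin{lemma}\label{one}
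Let $W\in\mathcal H$ satisfy $0\le\Re W\le\Re S_J(x)$ on $\T^2$, and
$\Re W=0$ on the graph $y=-x$. Then there is a bounded function $f\ge0$,
vanishing outside $J$, such that $\Re W=|x+y|^2f(x)$ on every carrier. The
same holds with $x$ and $y$ interchanged.
\end{lemma}

\begin{proof}
Write $W=\sum_{j\ge-1}W_j(x)y^j$, with $xW_j\in H^\infty(\D)$. For $j\ge2$,
the coefficient of $y^j$ in $\Re W$ is $W_j/2$. It vanishes outside $J$, so
$W_j=0$. Thus $W$ is a Laurent polynomial in $y$, and its values on graphs are
obtained by substitution. For almost every $x$, $\Re W(x,\cdot)$ is a
nonnegative trigonometric polynomial of degree at most $1$ that vanishes at
$-x$. It is therefore a multiple of $|x+y|^2$.
\end{proof}

\begin{theorem}\label{main2}
For $d\ge10$, the set of solvable Pick problems in $\D^d$ with algebraic data
is not recursively enumerable. In particular, no algorithm decides whether
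such a problem is solvable.
\end{theorem}

\begin{proof}
We may assume $d=10$. Given a Post instance, choose arcs $J$ and $J_0$ and
automorphisms $\gamma_1,\dots,\gamma_k$, all with algebraic data, so that
$J_0,\gamma_1(J),\dots,\gamma_k(J)$ are disjoint closed arcs in the interior
of $J$.

We define a system depending on a rational $\sigma>0$ and on a polynomial $H$
with coefficients in $\mathbb Q(i)$ and $H(0)>0$. There are three marked
unknowns, subject to the seed conditions for $S_{J_0}(x)$, $S_J(x)$ and
$S_J(y)$. The other unknowns are $W_0\in\mathcal E$ and
$W_1,\dots,W_k,V\in\mathcal E^7$. The unknown $W_0$ is marked, with the jets
of $|x+y|^2H(x)$. The remaining conditions are imposed at $t=1$, equations
being written as pairs of inequalities.
\begin{enumerate}
\item[(1)] Each component $W$ of $W_0,W_1,\dots,W_k,V$ satisfies
$0\le\Re W\le\Re\Sigma$ on $\T^2$, and $\Re W=0$ on the graph $y=-x$. Here
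$\Sigma$ is the first seed unknown for $W_0$, the second for $W_1,\dots,W_k$,
and the third for $V$.
\item[(2)] $\Re W_i=\Re V$ on the graph $x=\gamma_i(y)$, for $i=1,\dots,k$.
\item[(3)] $\Re V=(\Re W_0)\mathbf e+\sigma\sum_iM_i\Re W_i$ on the graph
$x=y$.
\item[(4)] $\Lambda(\Re V)\ge0$ on $\T^2$.
\end{enumerate}

{\it If one of these systems has a solution, then \eqref{post} holds.} By
Lemmas~\ref{seed} and~\ref{one}, at $t=1$ we have
$$
\Re W_i=|x+y|^2f_i(x)\quad(0\le i\le k),\qquad \Re V=|x+y|^2v(y),
$$
where $f_0\ge0$ vanishes outside $J_0$ and $v$ vanishes outside $J$. The mean
of $\Re W_0$ is $2H(0)>0$, so $f_0$ is positive on a set of positive measure.
The factor $|x+y|^2$ is nonzero almost everywhere on the graphs in (2) and
(3). Thus (2) gives $f_i=v\circ\gamma_i^{-1}$, and (3) becomes
\begin{equation}\label{self}
v=f_0\mathbf e+\sigma\sum_iM_i\,v\circ\gamma_i^{-1}.
\end{equation}
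The terms on the right are supported in the disjoint arcs $J_0$ and
$\gamma_i(J)$. By induction on $l$, for almost every $x\in J_0$,
\begin{equation}\label{words}
v(\gamma_{i_1}\circ\dots\circ\gamma_{i_l}(x))
=\sigma^lf_0(x)\,M_{i_1}\cdots M_{i_l}\mathbf e.
\end{equation}
So (4) implies \eqref{post}.

{\it If \eqref{post} holds, one of these systems has a regular solution.} The
operator $v\mapsto\sum_iM_i\,v\circ\gamma_i^{-1}$ is bounded on $C^2(\T)$. Fix
$\sigma$ smaller than the reciprocal of its norm. Choose a smooth $f_0\ge0$,
not identically zero and supported in the interior of $J_0$, with
$\hat f_0(j)\in\mathbb Q(i)$ for $0\le j\le8$. A small perturbation of any
such bump, made where it is positive, achieves the last condition.

The Neumann series gives a solution $v\in C^2(\T)$ of \eqref{self}. Its terms
are those in \eqref{words}, so $v$ has nonnegative components and
$\Lambda(v)\ge0$. Its support lies in $J_0\cup\bigcup_i\gamma_i(J)$. Put
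$f_i=v\circ\gamma_i^{-1}$. For $f\in C^2(\T)$ real, let
$f^+=\hat f(0)+2\sum_{j\ge1}\hat f(j)x^j$, a function in $A(\D)$ with real
part $f$. Take the three seeds themselves, and
$$
W_i=|x+y|^2f_i^+(x),\qquad V=|x+y|^2v^+(y),
$$
and let $H$ be the Taylor polynomial of $f_0^+$ of degree $8$. Conditions
(2)--(4) and the conditions on jets hold. The real part of each seed at $t=1$
is bounded below on the corresponding compact supports. So (1) also holds
after multiplying $f_0$ by a small positive rational.

This solution is regular. All the functions are continuous and Lipschitz in
$t$, and the inequalities on graphs involve only the $W_i$ and $V$, whose real
parts are Lipschitz in $(x,y)$.

Now apply Theorem~\ref{real} to each of these systems. From the Post instance
we compute a sequence of Pick problems in $\D^{10}$, with algebraic data, one
of which is solvable if and only if the instance has no match. If the solvable
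problems could be enumerated, so could the instances without a match,
contrary to Theorem~B.
\end{proof}

\begin{remark}
A criterion for solvability may be useful without being a decision procedure,
if it offers a finite certificate, such as a pair of matrices as in Theorem~A
or an identity involving sums of squares. Theorem~\ref{main2} excludes this as
well. For $d\ge10$, any sound family of certificates that can be checked by
an algorithm fails to cover some solvable Pick problem with algebraic data.
\end{remark}

Two questions remain open. The first is whether Pick interpolation is already
undecidable in $\D^3$. The second is to find the least number of nodes for
which the conclusions of Theorem~\ref{main1} hold; Lemma~\ref{suf} makes no
attempt at economy.

\end{document}
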